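\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[round]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\tor}{\mathbb{T}^2}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Per}{\operatorname{Per}}

\title{Uniform Hyperbolicity Suffices for Exponential Mixing\\ by Non-Monotonic Shears}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Myers Hill, Sturman and Wilson introduced a two-parameter family of toral maps composing non-monotonic shears, and proved exponential mixing where the stretching in a single iterate is strong. We show that the strength of the stretching plays no role: every uniformly hyperbolic, piecewise affine, area-preserving homeomorphism of the torus is Bernoulli and exponentially mixing. No assumption on the singularity set is needed. For the shear family this gives exponential mixing on the whole region where it was conjectured, and on an explicit larger window in which one of the derivative matrices is elliptic. New families of elliptic islands show that the main constant bounding this window, and the exponent describing its corner, cannot be improved. We also prove that the alternating sawtooth flow of Elgindi, Liss and Mattingly mixes exponentially at every amplitude $\alpha>2$, and that this threshold is sharp.
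\end{abstract}

\section{Introduction}

\subsection{Background}

A simple way to stir a fluid is to shear it alternately in two perpendicular directions. Observed once per period, such a flow on $\tor=\mathbb{R}^2/\mathbb{Z}^2$ is a homeomorphism $T$ preserving the Lebesgue measure $\mu$. The quality of the stirring is measured by the correlations
\[ C_n(\phi,\psi)=\int(\phi\circ T^n)\,\psi\d\mu-\int\phi\d\mu\int\psi\d\mu .\]

\begin{definition}
$T$ is \emph{exponentially mixing} if for each $\beta\in(0,1]$ there are $C>0$ and $\tau<1$ such that $|C_n(\phi,\psi)|\le C\tau^n\|\phi\|_{C^\beta}\|\psi\|_{C^\beta}$ for all $\beta$-H\"older $\phi,\psi$ and $n\ge0$. It is \emph{Bernoulli} if $(T,\mu)$ is isomorphic to a Bernoulli shift.
\end{definition}

When the shear profiles are not monotonic, material lines are folded back as well as stretched, and these properties become hard to verify. \citet{MSWa} studied the model $H=H_{(\xi,\eta)}=G_\xi\circ F_\eta$, where
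\[ F_\eta(x,y)=(x+f_\eta(y),y),\qquad G_\xi(x,y)=(x,y+f_\xi(x)),\qquad
f_\eta(t)=\begin{cases} t/(1-\eta), & 0\le t\le 1-\eta,\\ (1-t)/\eta, & 1-\eta\le t\le1,\end{cases}\]
and $0<\xi,\eta<1$. Two symmetries reduce the parameters to $\mathcal{P}=\{0<\xi\le\eta\le1-\xi\}$. Within $\mathcal P$ they found elliptic islands for all $\eta>1/2$, and in two further regions where $\eta(1-\xi)>1/3$. They proved hyperbolicity on $\mathcal{P}'=\mathcal{P}\cap\{4\eta(1-\xi)<1\}$, the set where all four derivative matrices are hyperbolic. Using \citet{KS} and \citet{CZ}, they obtained the Bernoulli property on a window $\mathcal{B}\subsetneq\mathcal{P}'$ and exponential mixing on a smaller window $\mathcal{E}$. Both windows express the requirement that one iterate stretches a segment more than the singularities cut it. On the diagonal $\xi=\eta$, for instance, $\mathcal{B}$ ends at $\eta\approx0.2389$ while $\mathcal{P}'$ extends to $1/2$.

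Their numerics indicated exponential mixing on all of $\mathcal{P}'$ and on the curve $4\eta(1-\xi)=1$ away from $(1/2,1/2)$, with mixing continuing past this curve. The expectation for $\mathcal{P}'$ is repeated in \citet{MSWc}, where $H_{(1/2,1/2)}$ is shown to be mixing with correlations $O(1/n)$. For the limiting family $\xi=0$, with $f_0(t)=t$, \citet{MSWb} proved the Bernoulli property for $\eta$ up to about $0.324$ and on a second interval, approximately $[0.415,0.491)$. Islands set in at $\eta=1/3$.

A similar gap appears for symmetric shears of variable amplitude. Let $T_\alpha$ be the composition of the horizontal and the vertical shear with the common profile $\alpha\dist(\cdot,\mathbb{Z})$, so that $T_2=H_{(1/2,1/2)}$. Up to an isometry this is the period map of the flow of \citet{ELM}, who proved exponential mixing for large $\alpha$. \citet{LM} made that result quantitative. They note that the sharp threshold is unknown and that $\alpha\ge4$ is likely to suffice.

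There is an extensive theory of hyperbolic maps with singularities. It includes the piecewise linear examples of \citet{Ch92}, the local ergodic theorem of \citet{LW}, and the results on correlations of \citet{Young}, \citet{Ch99}, \citet{DL} and \citet{BG}. These general theorems require the singularities to be suitably aligned with, or transverse to, the invariant cones, and the theorems on correlations leave mixing itself to be checked separately. We show that for piecewise affine homeomorphisms of $\tor$ nothing beyond hyperbolicity has to be checked.

\subsection{Statement of results}

By a \emph{partition} we mean a finite family of disjoint open convex polygons, its \emph{cells}, whose closures cover $\tor$. A homeomorphism is \emph{piecewise affine} if it is affine on each cell of some partition. We use the following cone-free notion of hyperbolicity, which is the quasi-Anosov condition of \citet{Mane}.

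\begin{definition}
A piecewise affine homeomorphism $T$ is \emph{uniformly hyperbolic} if there is $n_0\ge1$ such that
\begin{equation}\label{eq:UH}
\max\{|DT_z^{n_0}v|,\ |DT_z^{-n_0}v|\}\ge2|v|\qquad\text{for almost every $z$ and all $v\in\mathbb{R}^2$.}
\end{equation}
\end{definition}

\begin{thm}\label{thm:general}
Every uniformly hyperbolic, piecewise affine, area-preserving homeomorphism of $\tor$ is Bernoulli and exponentially mixing.
\end{thm}

For the shear family, \eqref{eq:UH} holds well outside $\mathcal{P}'$. Let $0\le\xi\le\eta<1/2$ with $\eta>0$. Define $\rho$, and also $\omega\in(0,\pi/2)$ when $4\eta(1-\xi)>1$, by
\[ \rho=\frac{2(1-2\eta)(1-\xi)}{1-2\xi},\qquad \tan^2\omega=4\eta(1-\xi)-1 .\]
Put $e(m)=1$ for even $m$ and $e(m)=2$ for odd $m$. Let $\mathcal{W}$ be the set of such $(\xi,\eta)$ for which either $4\eta(1-\xi)\le1$, or there is an integer $m\ge3$ with
\begin{equation}\label{eq:window}
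2m\omega<\pi\qquad\text{and}\qquad \rho\cos^{e(m)}\omega\ge\cos((m-1)\omega).
\end{equation}

\begin{thm}\label{thm:window}
For every $(\xi,\eta)\in\mathcal{W}$, the map $H_{(\xi,\eta)}$ is Bernoulli and exponentially mixing. Among the parameters $0\le\xi\le\eta<1/2$, $\eta>0$, the window $\mathcal{W}$ contains those satisfying any one of the following:
\begin{enumerate}[(i)]
\item $4\eta(1-\xi)\le1+\rho^2/4$;
\item $(1-2\eta)^2\ge4(1-2\xi)^3$;
\item $\eta(1-\xi)<1-1/\sqrt2$ and $(2-\eta)(1-\xi)\ge1$;
\item $\xi=0$ and $\eta<1/3$.
\end{enumerate}
\end{thm}

By (i), $\mathcal{W}$ is a neighbourhood in $\mathcal{P}$ of every point with $4\eta(1-\xi)\le1$ other than $(1/2,1/2)$. This confirms the numerical predictions recalled above. By (ii), the mixing parameters asymptotically fill the whole angle $\xi\le\eta<1/2$ at the corner $(1/2,1/2)$, where $\mathcal{P}'$ has only a cusp. Part (iv) closes the gap between $0.324$ and $1/3$. Our next result shows that the exponent in (ii) and the constant $1-1/\sqrt2$ in (iii) are optimal.

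\begin{thm}\label{thm:islands}
\begin{enumerate}[(a)]
\item There is a sequence of parameters in $\mathcal{P}\cap\{\eta<1/2\}$ tending to $(1/2,1/2)$, with $(1-2\eta)^2/(1-2\xi)^3\to1/4$, at each of which $H$ has an elliptic island.
\item Let $\eta_*=5/13$ and $\eta_*(1-\xi_*)=1-1/\sqrt2$, a boundary point of the region (iii). Then $H$ has an elliptic island at every $(\xi,\eta)$ close to $(\xi_*,\eta_*)$ with $\eta(1-\xi)>1-1/\sqrt2$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:saw}
$T_\alpha$ is Bernoulli and exponentially mixing for every real $\alpha>2$. It is not exponentially mixing for $\alpha=2$, and it is not ergodic for $\sqrt2<\alpha<2$.
\end{thm}

Together with the symmetries, Theorems \ref{thm:window} and \ref{thm:saw} settle the diagonal completely: for $0<\eta<1$, the map $H_{(\eta,\eta)}$ is exponentially mixing if and only if $\eta\ne1/2$.

Section \ref{sec:outline} states the results we quote and fixes a convenient partition. Section \ref{sec:hyp} proves \eqref{eq:UH} on $\mathcal{W}$. Sections \ref{sec:erg}--\ref{sec:rate} prove Theorem \ref{thm:general} and do not depend on section \ref{sec:hyp}. Theorems \ref{thm:window} and \ref{thm:islands} are completed in section \ref{sec:param}, and Theorem \ref{thm:saw} in section \ref{sec:special}. Section \ref{sec:disc} describes what remains open.

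\section{Proof Outline}\label{sec:outline}

The proof of Theorem \ref{thm:general} has two parts. First, a quantitative form of the argument of \citet{Hopf} bounds the perimeter of any level set of an eigenfunction. Since \eqref{eq:UH} makes a non-zero perimeter grow in forward or backward time, eigenfunctions are constant. Second, we show that the length measures on unstable segments form a totally bounded family in a suitable norm. This compactness turns weak mixing into a strict contraction. We quote two classical results.

\begin{thm}[\citealp{FO}]\label{thm:FO}
Let $T$ be an invertible measure-preserving map of a Lebesgue probability space with a finite generating partition $\mathcal{R}$. Suppose that $\sup_k\sum_{A,B}|\mu(A\cap B)-\mu(A)\mu(B)|\to0$ as $n\to\infty$, the sum being over $A\in\bigvee_{i=-k}^0T^{-i}\mathcal{R}$ and $B\in\bigvee_{i=n}^{n+k}T^{-i}\mathcal{R}$. Then $T$ is Bernoulli.
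\end{thm}

The perimeter $\Per(E)$ of a measurable set $E\subset\tor$ is the total variation of the distributional gradient of $\mathbf{1}_E$. It vanishes only if $\mu(E)\in\{0,1\}$. The essential boundary $\partial^*E$ is the set of points at which $E$ has neither density $0$ nor density $1$.

\begin{thm}[De Giorgi, Federer; see \citealp{AFP}, Theorems 3.59 and 3.61]\label{thm:DGF}
If $\Per(E)<\infty$, then $\partial^*E$ is countably $\mathcal{H}^1$-rectifiable and $\mathcal{H}^1(\partial^*E)=\Per(E)$.
\end{thm}

Call a convex set \emph{small} if it is the projection of a planar convex set of diameter less than $1/10$. The intersection of two small convex sets is again one. Let $T$ be as in Theorem \ref{thm:general}. Choose a partition $\mathcal{R}$ such that $T$ is affine on each cell, and all cells and their images are small. For an integer $N$ to be fixed, put
\[ S=T^N,\qquad \Q=\bigvee_{i=0}^{N-1}T^{-i}\mathcal{R},\qquad \Q_a^b=\bigvee_{i=a}^bS^{-i}\Q,\qquad \Q_n=\Q_0^{n-1}.\]
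By induction the cells of $\Q_n$ are small convex polygons, on which $S,\dots,S^n$ are affine with small images. Likewise $S^{\pm n}$ are affine with small images on the cells of $\Q_{-n}^n$. Let $\D$ be the union of the boundaries of the cells of $\Q$, and let $X'$ be the set of points whose full $S$-orbit avoids $\D$. Its complement is a countable union of segments.

Part (a) of the next lemma is the observation, credited to Newhouse in \citet{Buzzi}, that the singularities of a piecewise affine surface homeomorphism accumulate slowly at any one point.

\begin{lemma}\label{lem:setup}
There are $N$, $\Delta\ge1$, $\lambda\ge2\Delta$ and $\delta\in(0,1/10)$ such that:
\begin{enumerate}[(a)]
\item every set of diameter at most $\delta$ meets at most $\Delta$ cells of $\Q$;
\item $\max\{|DS_zv|,|DS_z^{-1}v|\}\ge\lambda|v|$ for all $z\in X'$ and $v\in\mathbb{R}^2$;
\item if $z\in X'$ and $v'=DS_zv$ satisfies $|v'|\ge|v|$, then $|DS_{Sz}v'|\ge\lambda|v'|$, and similarly for $S^{-1}$;
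\item at each $z\in X'$, each of $DS_z$ and $DS_z^{-1}$ expands some direction by at least $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $DT^{n_0}$ at least doubles $v\neq0$, then its image is shortened by $DT^{-n_0}$, so by \eqref{eq:UH} the image is in turn at least doubled by $DT^{n_0}$. The same holds in reverse time. Thus for $N=kn_0$ and $\lambda=2^k$, (b) holds almost everywhere. It then holds on all of $X'$, where $DS^{\pm1}$ are locally constant. Part (c) is (b) applied to $v'$. For (d), apply (b) to a vector not lengthened by $DS_z^{-1}$, or by $DS_z$; such vectors exist because area is preserved.

Suppose at most $r$ edges of $\mathcal{R}$ issue from any point, an edge passing through the point being counted twice. Near any $z$, the homeomorphism $T^i$ maps rays from $z$ injectively to rays from $T^iz$. Hence near $z$ the set $\D$ consists of at most $Nr$ rays from $z$, and some disc about $z$ meets at most $\Delta=Nr$ cells. Choose $k$ with $2^k\ge2kn_0r$, and then take $\delta$ below a Lebesgue number of the cover by these discs.
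\end{proof}

We fix this $N$, write $J=\#\Q$, and let $L\ge\lambda$ be a Lipschitz constant for $S^{\pm1}$. The letter $C$ denotes constants depending only on these data. By (b) and (c),
\begin{equation}\label{eq:twosided}
\max\{|DS_z^nv|,|DS_z^{-n}v|\}\ge\lambda^n|v|\qquad(z\in X',\ n\ge0).
\end{equation}
So the cells of $\Q_{-n}^n$ have diameter at most $\lambda^{-n}$. In particular $\Q$ is generating for $S$, and $\mathcal{R}$ is generating for $T$.

\section{Establishing uniform hyperbolicity}\label{sec:hyp}

\begin{prop}\label{prop:UH}
$H_{(\xi,\eta)}$ is uniformly hyperbolic for every $(\xi,\eta)\in\mathcal{W}$.
\end{prop}

We treat the two shears as separate steps. For an orbit avoiding the singularities write $H^nz=(u_{2n-1},u_{2n})$ and $DH^n_zv=(v_{2n-1},v_{2n})$. Then
\begin{equation}\label{eq:rec}
u_{k+1}=u_{k-1}+h_k\pmod 1,\qquad v_{k+1}=v_{k-1}+s_kv_k ,
\end{equation}
where $h_k$ and $s_k$ are the value and the slope at $u_k$ of $f_\eta$ for even $k$, and of $f_\xi$ for odd $k$. A \emph{run} is a finite interval of indices on which the signs of the $s_k$ alternate. Its \emph{length} is the number of indices in it.

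The first lemma applies to any two piecewise linear profiles with $|s_k|\ge1$. It is a summed version of the quadratic form method of \citet{Lew} and \citet{Woj}.

\begin{lemma}\label{lem:form}
Suppose there is $\kappa\in(0,1)$ such that, along almost every orbit,
\begin{equation}\label{eq:runcond}
2\cos\frac{\pi}{\ell+1}\le(1-\kappa)\sqrt{|s_ks_{k+1}|}
\end{equation}
whenever $k$ and $k+1$ lie in a run of length $\ell$. Then the composition of the two shears is uniformly hyperbolic.
\end{lemma}

\begin{proof}
Let $\epsilon_k$ be the sign of $s_k$. Multiply the second equation of \eqref{eq:rec} by $\epsilon_kv_k$ and sum:
\[ \sum_{k=a}^b|s_k|v_k^2=\epsilon_bv_bv_{b+1}-\epsilon_av_{a-1}v_a+\sum_{k=a}^{b-1}(\epsilon_k-\epsilon_{k+1})v_kv_{k+1}.\]
Split $[a,b]$ into maximal runs. Only pairs within a run contribute to the last sum. The adjacency matrix of a path with $\ell$ vertices has norm $2\cos(\pi/(\ell+1))$. Applying this to the vector $(\sqrt{|s_k|}\,|v_k|)_{k\in I}$ and using \eqref{eq:runcond}, we get for each run $I$
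\[ 2\sum_{k,k+1\in I}|v_kv_{k+1}|\le(1-\kappa)\sum_{k\in I}|s_k|v_k^2 .\]
Hence $\kappa\sum_{k=a}^bv_k^2\le|v_{a-1}v_a|+|v_bv_{b+1}|$.

Put $r_j=|DH_z^jv|^2$ and $\Sigma_n=\sum_{|j|\le n}r_j$. Taking $a=-2n$ and $b=2n-1$ gives $r_n+r_{-n}\ge2\kappa\Sigma_{n-1}$ for $n\ge1$. Therefore $\Sigma_n\ge(1+2\kappa)\Sigma_{n-1}$, and $r_n+r_{-n}\ge2\kappa(1+2\kappa)^{n-1}|v|^2$. This implies \eqref{eq:UH} for large $n_0$.
\end{proof}

Now let $0\le\xi\le\eta<1/2$, $\eta>0$, and put
\[ P=\frac1\eta>2,\qquad g=\frac1{1-\xi}\ge1,\qquad K=gP .\]
Call a run \emph{critical} if $s_k=-P$ at its even indices and $s_k=g$ at its odd ones, so that $|s_ks_{k+1}|=K$. When $K<4$ we have $K=4\cos^2\omega$, and we set
\begin{equation}\label{eq:c}
c=\frac{P-2}{4-K}>0,\qquad\text{so that}\qquad \rho=\frac{2(P-2)}{2P-K}=\frac{2c}{1+2c}.
\end{equation}
In this case a critical run iterates an elliptic matrix. The next lemma shows that it ends before tangent vectors have rotated too far.

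\begin{lemma}[Mapping Lemma]\label{lem:runs}
Suppose that a critical run contains $m\ge3$ even indices.
\begin{enumerate}[(a)]
\item If $K=4$, then $(m-2)(P-2)<2$.
\item If $K<4$ and $2m\omega<\pi$, then $\rho\cos^{e(m)}\omega<\cos((m-1)\omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
After shortening and shifting, the run is $2\le k\le2m$. On it $0<h_k<1$, and the representatives of the $u_k$ in $(0,1)$ are
\begin{equation}\label{eq:uh}
u_k=1-\eta h_k\quad(k\text{ even}),\qquad u_k=(1-\xi)h_k\quad(k\text{ odd}).
\end{equation}
For $2<k<2m$ we have $u_{k+1}=u_{k-1}+h_k-n_k$ with $n_k\in\{0,1\}$. Equivalently,
\begin{equation}\label{eq:h}
h_{k+1}=h_{k-1}+g(h_k-n_k)\quad(k\text{ even}),\qquad h_{k+1}=h_{k-1}-P(h_k-n_k)\quad(k\text{ odd}).
\end{equation}
If $k$ is even and $n_k=n_{k+1}=0$, then $h_{k+1}>h_k$ and so $h_{k+2}<0$. If $k$ is odd, $n_k=0$ and $n_{k+1}=1$, then $h_{k+1}<1-h_k$ and again $h_{k+2}<0$. Both are impossible. Since \eqref{eq:h} is unchanged by $(h_k,n_k)\mapsto(1-h_k,1-n_k)$, we conclude that
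\begin{equation}\label{eq:pattern}
n_{k+1}=1-n_k\quad(k\text{ even}),\qquad n_{k+1}=n_k\quad(k\text{ odd}).
\end{equation}
Use this rule to define $n_2$ and $n_{2m}$ as well. Let $w_k=h_k$ if $n_k=0$, and $w_k=1-h_k$ if $n_k=1$. Then \eqref{eq:h} becomes
\begin{equation}\label{eq:w}
w_{k-1}+gw_k+w_{k+1}=1\quad(k\text{ even}),\qquad w_{k-1}+Pw_k+w_{k+1}=1\quad(k\text{ odd}).
\end{equation}
Eliminating the odd terms, which are positive, we find that $a_j=w_{2j}$, $1\le j\le m$, satisfy
\begin{equation}\label{eq:a}
a_j>0,\qquad a_j+a_{j+1}<1,\qquad a_{j-1}+a_{j+1}=(K-2)a_j-(P-2).
\end{equation}
If $K=4$, the $m-1$ differences $a_{j+1}-a_j$ lie in $(-1,1)$ and decrease by $P-2$ at each step. This gives (a).

For (b), the sequence $(a_j+a_{m+1-j})/2$ also satisfies \eqref{eq:a}. As $K-2=2\cos2\omega$, this symmetric solution has the form $R\cos((2j-m-1)\omega)-c$. Positivity at $j=1$ gives $R\cos((m-1)\omega)>c$. The second inequality of \eqref{eq:a} at $j=\lfloor m/2\rfloor$ gives $2R\cos^{e(m)}\omega<1+2c$. Both cosines are positive, so eliminating $R$ and using \eqref{eq:c} proves (b).
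\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:UH}]
We check \eqref{eq:runcond}. A non-critical run of length at least two can occur only if $\xi>0$, and on it $|s_ks_{k+1}|=1/(\xi(1-\eta))>4$. So \eqref{eq:runcond} holds on these runs for small $\kappa$, whatever their length. The same is true of critical runs if $K>4$.

If $K=4$, critical runs have bounded length by Lemma \ref{lem:runs}(a), which again suffices. If $K<4$, take $m$ as in \eqref{eq:window}. By Lemma \ref{lem:runs}(b) no critical run contains $m$ even indices, so $\ell\le2m-1$. Then $2\cos(\pi/(\ell+1))\le2\cos(\pi/2m)<2\cos\omega=\sqrt K$, as required.
\end{proof}

\section{Establishing ergodicity}\label{sec:erg}

We return to the general map $S=T^N$ of section \ref{sec:outline}.

\begin{prop}\label{prop:wm}
Every eigenfunction of $S$ in $L^2(\mu)$ is constant. That is, $S$ is ergodic and weakly mixing.
\end{prop}

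For $z\in X'$, let $\gamma_s(z)$ be the set of $z'$ such that $S^nz'$ and $S^nz$ lie in the same cell of $\Q$ for all $n\ge0$. Define $\gamma_u(z)$ in the same way using $n\le-1$. These \emph{leaves} are convex, and two leaves of the same type are equal or disjoint. The length estimate below is the standard one, as in \citet{LW}.

\begin{lemma}\label{lem:leaves}
There is $a\in(0,1/2]$ such that, for each $z\in X'$, the leaves $\gamma_s(z)$ and $\gamma_u(z)$ lie on lines whose angle has sine at least $2a$. The set $Y_r$ of those $z\in X'$ for which both leaves contain a closed segment of half-length $r$ centred at $z$ satisfies $\mu(\tor\setminus Y_r)\le Cr$.
\end{lemma}

\begin{proof}
Take a vector at $S^nz$ expanded by at least $\lambda$ under $DS^{-1}$, pull it back to $z$, and normalise it. By Lemma \ref{lem:setup}(c), any limit $e_s$ of these unit vectors as $n\to\infty$ satisfies $|DS_z^ie_s|\le\lambda^{-i}$ for all $i\ge0$. Similarly there is a unit vector $e_u$ with $|DS_z^{-i}e_u|\le\lambda^{-i}$ for all $i\ge0$. By Lemma \ref{lem:setup}(b), $|DS_ze_u|\ge\lambda$. Hence $|e_u\pm e_s|\ge(\lambda-\lambda^{-1})/L$, which bounds the angle from below.

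If $z'\in\gamma_s(z)$, then $|DS_z^i(z'-z)|<1$ for all $i\ge0$. Area preservation gives $|\det(z'-z,e_s)|\le\lambda^{-i}$ for all $i$, so $\gamma_s(z)$ lies on the line with direction $e_s$. Likewise $\gamma_u(z)$ lies on the line with direction $e_u$.

Finally, $z\in Y_r$ as soon as $\dist(S^nz,\D)>r\lambda^{-|n|}$ for all $n\in\mathbb{Z}$. This fails on a set of measure at most $\sum_nCr\lambda^{-|n|}$.
\end{proof}

Call a set \emph{bi-saturated} if it agrees mod $0$ both with a set in the $\sigma$-algebra generated by $\{S^{-n}\Q\}_{n\ge0}$ and with a set in the $\sigma$-algebra generated by $\{S^{-n}\Q\}_{n\le-1}$.

\begin{lemma}\label{lem:per}
Every bi-saturated set $E$ has $\Per(E)\le C$.
\end{lemma}

\begin{proof}
Let $r$ be small. Two lines through $z$ and $z'$ making an angle $\beta>0$ meet within distance $|z-z'|/\sin\beta$ of both points. Distinct leaves of the same type cannot meet. So for $z,z'\in Y_r$, the angle between their stable leaves has sine at most $|z-z'|/r$, and the same holds for their unstable leaves. Thus both direction fields are Lipschitz on $Y_r$.

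Let $\Omega=\{(z,z')\in Y_r\times Y_r:|z-z'|\le ar\}$. For $(z,z')\in\Omega$ the angle between $\gamma_s(z)$ and $\gamma_u(z')$ has sine at least $a$. These leaves therefore meet at a point $[z,z']$ within $|z-z'|/a\le r$ of both $z$ and $z'$. This point has the future itinerary of $z$ and the past itinerary of $z'$, so it lies in $X'$. The map $\Theta(z,z')=([z,z'],[z',z])$ is Lipschitz on $\Omega$. Moreover, on
\[ \Omega'=\{(z,z')\in Y_{2r}\times Y_{2r}:|z-z'|\le a^2r/2\}\]
we have $\Theta(\Omega')\subset\Omega$ and $\Theta\circ\Theta=\mathrm{id}$.

Let $E^s,E^u\subset X'$ be the future and past measurable versions of $E$, and let $Z$ be the null set $E^s\triangle E^u$. The pairs in $\Omega'$ with $[z,z']\in Z$ lie in $\Theta(\Omega\cap(Z\times\tor))$. This is a Lipschitz image of a null set, so it is null. For all other pairs in $\Omega'$,
\[ \mathbf{1}_{E^s}(z)=\mathbf{1}_{E^s}([z,z'])=\mathbf{1}_{E^u}([z,z'])=\mathbf{1}_{E^u}(z').\]
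By Fubini's theorem and Lemma \ref{lem:leaves},
\[ \int|\mathbf{1}_E(z+h)-\mathbf{1}_E(z)|\d\mu(z)\le2\mu(\tor\setminus Y_{2r})\le Cr \]
for almost every $h$ with $|h|\le a^2r/2$, and by continuity for every such $h$. Taking $r=2|h|/a^2$, we see that the difference quotients of $\mathbf{1}_E$ are bounded in $L^1$ independently of $E$. So its partial derivatives are measures of uniformly bounded mass.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wm}]
Let $\psi\circ S=\zeta\psi$ with $|\zeta|=1$. The conditional expectations $\psi_k$ of $\psi$ on $\Q_{-k}^{k-1}$ converge to $\psi$ in $L^2$, and hence so do $\zeta^{\mp k}\psi_k\circ S^{\pm k}$. These functions depend only on the future, respectively the past, itinerary. Thus $E=\psi^{-1}(U)$ is bi-saturated for every Borel $U\subset\mathbb{C}$. Since $S^nE=\psi^{-1}(\zeta^nU)$ mod $0$, Lemma \ref{lem:per} gives $\Per(S^nE)\le C$ for all $n\in\mathbb{Z}$.

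Bi-Lipschitz maps preserve points of density $0$ and $1$, so $\partial^*(S^nE)=S^n(\partial^*E)$. Fix $n\ge1$ and split $\partial^*E$ into disjoint Borel pieces $\Gamma_A\subset\overline A$, $A\in\Q_{-n}^n$. By continuity $S^{\pm n}$ are affine on $\overline{A}$, with linear parts $\Lambda_A^\pm$. Let $t$ be the approximate unit tangent to $\partial^*E$. Theorem \ref{thm:DGF}, the area formula and \eqref{eq:twosided} give
\[ 2C\ge\Per(S^nE)+\Per(S^{-n}E)=\sum_A\int_{\Gamma_A}\big(|\Lambda_A^+t|+|\Lambda_A^-t|\big)\d\mathcal{H}^1\ge\lambda^n\Per(E).\]
Hence $\Per(E)=0$ and $\mu(E)\in\{0,1\}$. As $U$ was arbitrary, $\psi$ is constant.
\end{proof}

\section{Establishing the Bernoulli property}\label{sec:bern}

We verify the hypothesis of Theorem \ref{thm:FO} with an exponential rate.

\begin{prop}\label{prop:wb}
There is $\tau<1$ such that, for all $k\ge0$ and $n\ge1$,
\[ \sum_{A\in\Q_{-k}^0}\ \sum_{B\in\Q_n^{n+k}}|\mu(A\cap B)-\mu(A)\mu(B)|\le C\tau^n .\]
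\end{prop}

Growth lemmas and measures carried by unstable curves are standard in the theory of billiards (\citealp{Ch99,CM}), and our norm is modelled on the length-weighted norms of \citet{DL}. The usual transversality assumption is replaced by Lemmas \ref{lem:near} and \ref{lem:memory}.

An \emph{unstable segment} is an open segment $W$, contained in a cell of $\Q$, such that $W\setminus X'$ is countable and $|SW|\ge\lambda|W|>0$. Write $\nu_W$ for normalised length on $W$. Open subsegments of $W$ are unstable, and by Lemma \ref{lem:setup}(c) so are the non-empty intersections of $SW$ with cells of $\Q$. For $z\in W\cap A$ with $A\in\Q_{n+1}$, let $W_n(z)$ be the unstable segment $S^n(W\cap A)$. Since affine maps preserve normalised length, and images of cells are small,
\begin{equation}\label{eq:push}
S^n_*\nu_W=\int\nu_{W_n(z)}\d\nu_W(z),\qquad\text{and}\qquad |W\cap A|\le\lambda^{-n}\quad(A\in\Q_n).
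\end{equation}

\begin{lemma}[Growth Lemma]\label{lem:growth}
With $C_0=2J/\delta$, every unstable segment $W$ satisfies
\[ \int|W_n(z)|^{-1}\d\nu_W(z)\le2^{-n}|W|^{-1}+C_0\qquad(n\ge0).\]
\end{lemma}

\begin{proof}
For $n=1$ the integral equals $k/|SW|$, where $k$ is the number of cells met by $SW$. If $|SW|\le\delta$, this is at most $\Delta/(\lambda|W|)\le1/(2|W|)$. Otherwise it is at most $J/\delta$. Iterate the resulting bound $1/(2|W|)+J/\delta$.
\end{proof}

An unstable segment may run along a singularity line. Its images, however, cannot keep much of their mass there.

\begin{lemma}\label{lem:near}
For every unstable segment $W$ and $1\le j\le n$,
\[ \nu_W\{z:\dist(S^nz,\D)\le L^{-j}\}\le C2^{-j}/|W| .\]
\end{lemma}

\begin{proof}
First let $n=j$. Cover the $L^{-j}$-neighbourhood of $\D$ by at most $CL^j$ discs $U$ of diameter $\delta L^{-j}$. The sets $S^{-i}U$, $1\le i\le j$, have diameter at most $\delta$, so $S^{-j}U$ meets at most $\Delta^j$ cells $A\in\Q_j$. For each of these, $S^j(W\cap A)\cap U$ is a single segment, of length at most $\delta L^{-j}$. Hence $|W\cap S^{-j}U|\le\Delta^j\lambda^{-j}\delta L^{-j}\le2^{-j}L^{-j}$, and we sum over the discs. For $n>j$, apply this case to each $W_{n-j}(z)$ and use \eqref{eq:push} and Lemma \ref{lem:growth}.
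\end{proof}

For $A\in\Q_{n+1}$, let $\hat A$ be the cell of $\Q_n$ containing it. The next lemma says that, given a long itinerary, the distribution of the next symbol hardly depends on the initial segment.

\begin{lemma}\label{lem:memory}
There are $\theta<1$ and numbers $p_n(A)\ge0$, for $n\ge1$ and $A\in\Q_{n+1}$, such that every unstable segment $W$ satisfies
\[ \sum_{A\in\Q_{n+1}}\big|\nu_W(A)-p_n(A)\,\nu_W(\hat A)\big|\le C\theta^n/|W| .\]
\end{lemma}

\begin{proof}
Fix an integer $l\ge1$ with $\lambda^l\ge L^2$. Put $j=\lfloor n/(l+1)\rfloor$ and $k=n-j\ge lj$. We may assume $j\ge1$, taking $p_n=0$ for the finitely many other $n$.

Let $E\in\Q_{k+1}$. The linear part of $S^k$ on $E$ has norm at least $\lambda^k$ and determinant $\pm1$. So $S^kE$ lies within $\lambda^{-k}\le L^{-2j}$ of a line. Let $\Pi$ be the orthogonal projection onto this line, and let $\Gamma$ be the segment $\Pi(S^kE)$. The cells of $\Q_{n+1}$ inside $E$ have the form $A=E\cap S^{-k}B$ with $B\in\Q_{j+1}$, and then $\hat A=E\cap S^{-k}\hat B$. For every $B\in\Q_{j+1}$ set
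\[ p_E(B)=|\Gamma\cap B|\,/\,|\Gamma\cap\hat B|,\]
with $0/0=0$, and define $p_n(A)=p_E(B)$. These numbers do not depend on $W$. They sum to at most $1$ over the cells $B$ with a given $\hat B$.

Suppose $V=S^k(W\cap E)$ is non-empty. We claim that
\begin{equation}\label{eq:claim}
\sum_{B\in\Q_{j+1}}\big|\nu_V(B)-p_E(B)\nu_V(\hat B)\big|\le4b(V)+\frac{4\lambda^{-j}}{|V|},
\end{equation}
where $b(V)$ is the $\nu_V$-measure of the set of $z$ with $\dist(S^iz,\D)\le L^{-j}$ for some $0\le i\le j$. For $z\in V$ and $i\le j$ we have $\dist(S^iz,S^i\Pi z)\le L^{-j}$. So outside that set, $z$ and $\Pi z$ lie in the same cell of $\Q_{j+1}$. Writing $\nu=\Pi_*\nu_V$, we get $\sum_B|\nu_V(B)-\nu(B)|\le2b(V)$, and likewise for the cells of $\Q_j$.

The measure $\nu$ is uniform on an interval $I\subset\Gamma$, possibly a point. If $\hat B$ contains no endpoint of $I$, then the interval $\Gamma\cap\hat B$ is either contained in $I$ or disjoint from it. In both cases $\nu(B)=p_E(B)\nu(\hat B)$. Such cells therefore contribute at most $4b(V)$ in total to \eqref{eq:claim}. There are at most two other cells $\hat B$, and by \eqref{eq:push} each contributes at most $2\nu_V(\hat B)\le2\lambda^{-j}/|V|$. This proves the claim.

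Multiply \eqref{eq:claim} by $\nu_W(E)$ and sum over $E$. The sum in the lemma is then at most
\[ 4\sum_{i=0}^j\nu_W\{z:\dist(S^{k+i}z,\D)\le L^{-j}\}+4\lambda^{-j}\int|W_k(z)|^{-1}\d\nu_W(z).\]
By Lemmas \ref{lem:near} and \ref{lem:growth} this is at most $C(j+1)2^{-j}/|W|$, and $j$ grows linearly with $n$.
\end{proof}

Fix $q\in(0,1)$ so small that $\vartheta=\theta^{1-q}J^q<1$. Let $\mathcal{F}$ be the space of real functions on $X'$ which are constant on the cells of some $\Q_n$. Give it the norm
\[ \|\phi\|=\sup_W|W|^q\,|\nu_W(\phi)|\le\|\phi\|_\infty ,\]
the supremum being over unstable segments. Let $\|\cdot\|_*$ be the dual norm, so that $\|\nu_W\|_*\le|W|^{-q}$.

Let $\mathcal{M}_Z$ be the set of mixtures $\int\nu_W\d\pi(W)$, where $\pi$ is a probability measure on unstable segments with $\int|W|^{-1}\d\pi\le Z$. Lemma \ref{lem:growth} gives $S_*^n\mathcal{M}_Z\subset\mathcal{M}_{Z+C_0}$. Also $\mu\in\mathcal{M}_J$. To see this, slice each cell of $\Q$ into chords parallel to a direction given by Lemma \ref{lem:setup}(d). All but countably many of the chords are unstable segments, and $\int|W|^{-1}\d\pi$ is the sum of the transverse widths of the cells.

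\begin{lemma}\label{lem:compact}
Each $\mathcal{M}_Z$ is totally bounded for $\|\cdot\|_*$. Each $\nu_W$ is a $\|\cdot\|_*$-limit of measures in $\mathcal{M}_{2/|W|}$ which have bounded densities with respect to $\mu$.
\end{lemma}

\begin{proof}
Let $W,W'$ be unstable segments of length at least $\varepsilon$, and put $d_n(W,W')=\sum_{A\in\Q_n}|\nu_W(A)-\nu_{W'}(A)|$. We first prove that
\begin{equation}\label{eq:modulus}
\|\nu_W-\nu_{W'}\|_*\le C\varepsilon^{-1}\big(J^{qn}d_n(W,W')^{1-q}+\vartheta^n\big)\qquad(n\ge1).
\end{equation}
In sums involving $\nu_{W\cap A}$, cells missing $W$ are omitted. If $|t_A|\le\nu_W(A)$ for $A\in\Q_n$, then H\"older's inequality gives
\begin{equation}\label{eq:holder}
\Big\|\sum_At_A\nu_{W\cap A}\Big\|_*\le\sum_A|t_A|\,|W\cap A|^{-q}\le\Big(\sum_A|t_A|\Big)^{1-q}\big(J^n/\varepsilon\big)^q .
\end{equation}
For a cell $A$ of any $\Q_k$ let $\chi(A)=\min\{\nu_W(A),\nu_{W'}(A)\}$. Put $\beta_k=\sum_{A\in\Q_k}\chi(A)\nu_{W\cap A}$, and define $\beta_k'$ in the same way from $W'$. By \eqref{eq:holder}, $\|\nu_W-\beta_n\|_*\le d_n^{1-q}(J^n/\varepsilon)^q$. Next,
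\[ \beta_k-\beta_{k+1}=\sum_{A\in\Q_{k+1}}t_A\nu_{W\cap A},\qquad t_A=\chi(\hat A)\frac{\nu_W(A)}{\nu_W(\hat A)}-\chi(A).\]
Both terms of $t_A$ lie in $[0,\nu_W(A)]$. Write $e_W(A)=|\nu_W(A)-p_k(A)\nu_W(\hat A)|$. The first term differs from $p_k(A)\chi(\hat A)$ by at most $e_W(A)$, and the second by at most $\max\{e_W(A),e_{W'}(A)\}$. So Lemma \ref{lem:memory} gives $\sum_A|t_A|\le C\theta^k/\varepsilon$, and \eqref{eq:holder} gives $\|\beta_k-\beta_{k+1}\|_*\le C\vartheta^k/\varepsilon$. The same bounds hold for $W'$. For each $\phi\in\mathcal{F}$ we have $\beta_k(\phi)=\beta_k'(\phi)$ once $k$ is large, so summing over $k\ge n$ yields \eqref{eq:modulus}.

Now consider $\mathcal{M}_Z$. Discarding the segments shorter than $\varepsilon$ changes any of its elements by at most $\varepsilon^{1-q}Z$. Take $n$ large, and sort the remaining segments into finitely many classes according to the approximate value of the vector $(\nu_W(A))_{A\in\Q_n}$. By \eqref{eq:modulus} we can arrange that each class has $\|\cdot\|_*$-diameter at most $\varepsilon$. Replacing each segment by a representative of its class, we see that $\mathcal{M}_Z$ lies within $\varepsilon^{1-q}Z+\varepsilon$ of a bounded finite-dimensional set. Hence it is totally bounded.

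For the second assertion, trim a small amount from each end of $W$, and consider the translates $W'$ of the trimmed segment by sufficiently short normal vectors. They lie in the same cell as $W$, and all but countably many are unstable. Almost every point of $W$ lies in an open cell of $\Q_n$. So for any fixed $n$ we can make $d_n(W,W')$ uniformly small. By \eqref{eq:modulus} the average of the $\nu_{W'}$, which is normalised area on a thin rectangle, can be made arbitrarily close to $\nu_W$.
\end{proof}

\begin{lemma}\label{lem:contract}
There is $\tau<1$ such that $\|\phi\circ S^n\|\le C\tau^n\|\phi\|$ for all $n\geq0$ and all $\phi\in\mathcal{F}$ with $\mu(\phi)=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:push}, Jensen's inequality and Lemma \ref{lem:growth}, every $\phi\in\mathcal{F}$ satisfies
\begin{equation}\label{eq:short}
|W|^q\,|\nu_W(\phi\circ S^n)|\le(2^{-n}+C_0|W|)^q\,\|\phi\| .
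\end{equation}
In particular the operators $S^n_*$ are uniformly bounded for $\|\cdot\|_*$.

Let $\nu\in\mathcal{M}_Z$ have bounded density. The space $\mathcal{F}$ is spanned by countably many functions. So weak mixing (Proposition \ref{prop:wm}) provides $n_i\to\infty$ with $S_*^{n_i}\nu(\phi)\to\mu(\phi)$ for all $\phi\in\mathcal{F}$. As $\mathcal{M}_{Z+C_0}$ is totally bounded, $\|S_*^{n_i}\nu-\mu\|_*\to0$. Since the $S_*^n$ are uniformly bounded and fix $\mu$, it follows that $\|S_*^n\nu-\mu\|_*\to0$ along all $n$.

By the approximation in Lemma \ref{lem:compact} and the uniform bound, $\|S_*^n\nu_W-\mu\|_*\to0$ for each $W$. For any $\varepsilon>0$ this convergence is uniform over $|W|\ge\varepsilon$, because these $\nu_W$ lie in the totally bounded set $\mathcal{M}_{1/\varepsilon}$.

Choose $\varepsilon$ with $(2C_0\varepsilon)^q\le1/2$. Then choose $n_1$ such that $2^{-n_1}\le C_0\varepsilon$, and $\|S_*^{n_1}\nu_W-\mu\|_*\le1/2$ whenever $|W|\ge\varepsilon$. Using \eqref{eq:short} for the shorter segments, we obtain $\|\phi\circ S^{n_1}\|\le\|\phi\|/2$ when $\mu(\phi)=0$. The lemma follows by iteration.
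\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wb}]
By invariance, the sum to be estimated equals
\[ \sum_{A,B\in\Q_{k+1}}|\mu(A\cap S^{-k-n}B)-\mu(A)\mu(B)|=\sum_{A\in\Q_{k+1}}\int_A\phi_A\circ S^{k+n}\d\mu ,\]
where $\phi_A=\sum_B\pm(\mathbf{1}_B-\mu(B))$ for suitable signs. These functions lie in $\mathcal{F}$, have mean zero, and satisfy $\|\phi_A\|\le2$. Write $\mu=\int\nu_W\d\pi(W)$ as an element of $\mathcal{M}_J$. By Lemma \ref{lem:contract} the right-hand side is
\[ \int\sum_A\nu_W(A)\,\nu_{S^k(W\cap A)}(\phi_A\circ S^n)\d\pi(W)\le C\tau^n\iint|W_k(z)|^{-q}\d\nu_W(z)\d\pi(W).\]
By Lemma \ref{lem:growth}, the double integral is at most $(J+C_0)^q$.
\end{proof}

\section{Rate of mixing}\label{sec:rate}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We have $\Q_a^b=\bigvee_{i=aN}^{bN+N-1}T^{-i}\mathcal{R}$, and the sum in Proposition \ref{prop:wb} can only decrease when the two partitions are coarsened. So the generating partition $\mathcal{R}$ satisfies the hypothesis of Theorem \ref{thm:FO}, and $T$ is Bernoulli.

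Let $\phi,\psi$ have $C^\beta$ norm at most $1$, and put $k=\lfloor n/3\rfloor$. Replacing them by their averages over the cells of $\Q_{-k}^k$ changes them by at most $\lambda^{-\beta k}$. After this replacement $\psi$ is $\Q_{-k}^k$-measurable and $\phi\circ S^n$ is $\Q_{n-k}^{n+k}$-measurable. Proposition \ref{prop:wb} and invariance then give
\[ |C_{nN}(\phi,\psi)|\le C\big(\lambda^{-\beta k}+\tau^{n-2k}\big),\]
which is exponentially small in $n$. For the times $nN+r$ with $0\le r<N$, apply this to $\phi\circ T^r$, noting that $T$ is Lipschitz.
\end{proof}

\section{The two dimensional parameter space}\label{sec:param}

\subsection{Parameter space symmetries}

We recall the reduction of \citet{MSWa}. Exchanging $x$ and $y$ conjugates $H_{(\xi,\eta)}$ to $F_\xi\circ G_\eta$, which $G_\eta$ conjugates to $H_{(\eta,\xi)}$. Since $f_\eta(1-t)=f_{1-\eta}(t)$, the map $z\mapsto-z$ conjugates $H_{(\xi,\eta)}$ to $(F_{1-\eta}\circ G_{1-\xi})^{-1}$, and hence $H_{(\xi,\eta)}$ is conjugate to $H_{(1-\xi,1-\eta)}^{-1}$. All these conjugacies are bi-Lipschitz and preserve area. Our results on $\mathcal{P}$ therefore carry over to its three reflected copies.

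\subsection{Mixing properties}

\begin{proof}[Proof of Theorem \ref{thm:window}]
The first assertion follows from Proposition \ref{prop:UH} and Theorem \ref{thm:general}. For the inclusions we may assume $K<4$, and we must find $m$ satisfying \eqref{eq:window}.

(i) The hypothesis reads $2\tan\omega\le\rho$. By \eqref{eq:c} we have $\rho<1$, so $\omega<\pi/6$. The largest integer $m$ with $2m\omega<\pi$ is therefore at least $3$. It satisfies $(m-1)\omega\ge\pi/2-2\omega$, whence
\[ \cos((m-1)\omega)\le\sin2\omega=2\tan\omega\cos^2\omega\le\rho\cos^{e(m)}\omega .\]

(ii) Put $X=1-2\xi$ and $Y=1-2\eta$. Then $4\eta(1-\xi)-1=(1-Y)(1+X)-1\le X$ and $\rho\ge Y/X$. So $Y^2\ge4X^3$ implies (i).

(iii) Take $m=4$. The first hypothesis says $K>2+\sqrt2$, that is, $\omega<\pi/8$. The second says $K\le2P-1$. Hence
\[ \rho-\frac{\cos3\omega}{\cos\omega}=\frac{2(P-2)}{2P-K}-(K-3)=\frac{(4-K)(2P-K-1)}{2P-K}\ge0 .\]

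(iv) Take $m=3$. Here $\eta<1/3$ gives $\omega<\pi/6$, and $\rho=2-4\eta=1-\tan^2\omega=\cos2\omega/\cos^2\omega$.
\end{proof}

\subsection{Elliptic islands}

Suppose that a periodic orbit avoids the singularities, and that the derivative over one period has trace in $(-2,2)$. Near the orbit the return map is affine and preserves a family of ellipses. The small ellipses form an \emph{elliptic island}, and the map is not ergodic. We construct such orbits by closing up a critical run.

\begin{lemma}\label{lem:island}
Let $m\ge4$ be even, and let $0<\xi\le\eta<1/2$ be such that $\omega=\pi/2m$. Take $i\in\{0,1\}$ and put $R=\big(c/(1-\eta)-i\big)\cot\omega$. Suppose that
\begin{equation}\label{eq:exist}
c<P-1,\qquad R\sin2\omega>c,\qquad 2R\cos^2\omega<1+2c .
\end{equation}
Then $H$ has an elliptic island at all sufficiently close parameters with $\omega>\pi/2m$.
\end{lemma}

\begin{proof}
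Define $w_{2j}=a_j=R\sin(2j\omega)-c$ for $0\le j\le m$, and $w_{2j+1}=\eta(1-a_j-a_{j+1})$ for $0\le j<m$. These satisfy \eqref{eq:w} for $1\le k\le2m-1$, and $w_0=w_{2m}=-c$. By \eqref{eq:exist} we have $a_j>0$ for $0<j<m$. As $m$ is even, we also have
\[ 1-P<-c<a_j+a_{j+1}\le2R\cos^2\omega-2c<1\qquad(0\le j<m).\]
It follows that $0<w_k<1$ for $1\le k\le2m-1$.

Let $n_0=0$ and define the other $n_k$ by \eqref{eq:pattern}. Put $h_k=w_k$ if $n_k=0$ and $h_k=1-w_k$ otherwise, and define $u_k$ by \eqref{eq:uh}. Reversing the calculation in Lemma \ref{lem:runs} shows that $(u_k)$ obeys the first equation of \eqref{eq:rec} for $1\le k\le2m-1$, and that these indices form a critical run.

Since $4$ divides $2m$, we have $n_{2m-1}=n_{2m}=0$ and $n_1=1$. Hence $u_{2m}=u_0\equiv\eta c\pmod 1$, and $0<\eta c<1-\eta$. Using $w_{2m-1}=w_1$ and $P-2=c(4-K)$,
\[ u_1-u_{2m-1}=(1-\xi)(1-2w_1)=\frac{P-2-4c+2R\sin2\omega}{K}=R\tan\omega-c=f_\eta(\eta c)-i .\]
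So the sequence closes up, and $(u_{2m-1},u_0)$ is a fixed point of $H^m$ whose orbit avoids the singularities.

For this itinerary the derivative over one period is
\[ M^m\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad M=\begin{pmatrix}1&-P\\ g&1-K\end{pmatrix},\qquad b=P+\frac1{1-\eta}.\]
The matrix $-M$ has eigenvalues $e^{\pm2\sqrt{-1}\,\omega}$. Thus, at the given and at nearby parameters, the trace of this product is
\[ 2\cos2m\omega-bg\,\frac{\sin2m\omega}{\sin2\omega}.\]
At the given parameters it equals $-2$. Then $1$ is not an eigenvalue, so the orbit persists nearby with the same itinerary. When $2m\omega=\pi+t$ with $t>0$ small, the trace is $-2\cos t+bg\sin t/\sin2\omega\in(-2,2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:islands}]
(a) For large even $m$, let $\omega=\pi/2m$, $P=2+\tan\omega\sin^2\omega$, $\eta=1/P$ and $1-\xi=P/(4\cos^2\omega)$. Then $1-2\eta\sim\omega^3/2$ and $1-2\xi\sim\omega^2$ as $m\to\infty$. Also $c=\frac14\tan\omega$, so with $i=0$ we have $R=1/(4(1-\eta))\in(1/4,1/2)$. This gives $R\sin2\omega>2c\cos^2\omega>c$, and the other two inequalities of \eqref{eq:exist} are immediate. For each $m$, take parameters supplied by Lemma \ref{lem:island} close enough to preserve the two asymptotic relations.

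(b) Here $\omega=\pi/8$, $P=13/5$ and $\xi_*=0.238\ldots$, so that $(2-\eta_*)(1-\xi_*)>1$. Take $m=4$ and $i=1$. Then
\[ c=\tfrac{3}{10}(2+\sqrt2)=1.024\ldots,\qquad R=\tfrac1{80}(76+37\sqrt2)=1.604\ldots\]
Hence $c<P-1$, $R\sin2\omega=1.134\ldots>c$, and $2R\cos^2\omega=2.738\ldots<1+2c$. Lemma \ref{lem:island} applies.
\end{proof}

\section{Special case: symmetric shears}\label{sec:special}

\begin{proof}[Proof of Theorem \ref{thm:saw}]
For $T_\alpha$ all slopes $s_k$ equal $\pm\alpha$. If $\alpha>2$, then \eqref{eq:runcond} holds with $\kappa=1-2/\alpha$. Lemma \ref{lem:form} and Theorem \ref{thm:general} give the first assertion.

Let $\alpha>\sqrt2$, and put $d=1/(\alpha(\alpha+2))$ and $d'=(1+\alpha)d$. Then $0<d<d'<1/2$ and $(1+\alpha)d'=1+d$. Applying the two shears in turn,
\[ (d,-d)\mapsto(d',-d)\mapsto(d',-d')\mapsto(d,-d')\mapsto(d,-d)\pmod 1 .\]
So $z_0=(d,-d)$ has period two under $T_\alpha$, and its orbit avoids the singularities. The derivative of $T_\alpha^2$ at $z_0$ is $M^2$, where
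\[ M=\begin{pmatrix}1&-\alpha\\ \alpha&1-\alpha^2\end{pmatrix},\qquad \operatorname{tr}M^2=(2-\alpha^2)^2-2 .\]
For $\sqrt2<\alpha<2$ this trace lies in $(-2,2)$, so there is an elliptic island.

For $\alpha=2$ the matrix $M^2$ is unipotent, so $\|M^{2n}\|=O(n)$. This is the sticking behaviour identified in \citet{MSWa,MSWc}, and we check that it rules out exponential mixing. Fix a small disc $U$ about $z_0$ on which $T_2^2$ is affine, and a Lipschitz $\phi$ of mean $1$ vanishing on $U$. Let $\psi_n(z)=\max\{\varepsilon/n-\dist(z,z_0),0\}$. For small fixed $\varepsilon$, the support of $\psi_n$ stays in $U$ for $n$ iterates of $T_2^2$. Hence $|C_{2n}(\phi,\psi_n)|=\int\psi_n\d\mu=\pi\varepsilon^3/(3n^3)$, although the $\psi_n$ have bounded Lipschitz norms.
\end{proof}

\section{Discussion}\label{sec:disc}

\subsection{Beyond the mixing window}

We have not classified the whole parameter square. Theorem \ref{thm:islands} shows that $\mathcal{W}$ touches the non-ergodic parameters and has the correct order of contact with the line $\eta=1/2$. We do not claim that it contains every mixing parameter, and the second Bernoulli interval of \citet{MSWb} on $\xi=0$ lies outside it. We likewise make no claim about $T_\alpha$ for $\alpha\le\sqrt2$.

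Theorem \ref{thm:general} does reduce further progress to a finite question. For given parameters and $n_0$, condition \eqref{eq:UH} involves only the finitely many matrix products realised by orbits of length $2n_0$. It would be interesting to know whether, for almost every $(\xi,\eta)$, the map $H$ either satisfies \eqref{eq:UH} or has an elliptic island.

\subsection{Comparison with one-step expansion}

A one-step estimate compares a single expansion factor with the four pieces into which a short segment may be cut. Continuity makes the number of pieces grow only linearly with the iterate, so any exponential expansion eventually dominates. Continuity is used again in section \ref{sec:erg}, where it ensures that the essential boundary of a set is carried along by the map. The cost of this generality is that Lemma \ref{lem:contract} rests on compactness and gives no explicit value of $\tau$. In particular, it remains open how the mixing rate degenerates as $(\xi,\eta)\to(1/2,1/2)$ within $\mathcal{W}$, or as $\alpha\downarrow2$.

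\begin{thebibliography}{}

\bibitem[Ambrosio et~al., 2000]{AFP}
Ambrosio, L., Fusco, N., and Pallara, D. (2000).
\newblock {\em Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press.

\bibitem[Baladi and Gou\"ezel, 2010]{BG}
Baladi, V. and Gou\"ezel, S. (2010).
\newblock Banach spaces for piecewise cone-hyperbolic maps. {\em Journal of Modern Dynamics}, 4:91--137.

\bibitem[Buzzi, 2009]{Buzzi}
Buzzi, J. (2009).
\newblock Maximal entropy measures for piecewise affine surface homeomorphisms. {\em Ergodic Theory and Dynamical Systems}, 29:1723--1763.

\bibitem[Chernov, 1992]{Ch92}
Chernov, N. (1992).
\newblock Ergodic and statistical properties of piecewise linear hyperbolic automorphisms of the 2-torus. {\em Journal of Statistical Physics}, 69:111--134.

\bibitem[Chernov, 1999]{Ch99}
Chernov, N. (1999).
\newblock Decay of correlations and dispersing billiards. {\em Journal of Statistical Physics}, 94:513--556.

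\bibitem[Chernov and Markarian, 2006]{CM}
Chernov, N. and Markarian, R. (2006).
\newblock {\em Chaotic Billiards}. American Mathematical Society.

\bibitem[Chernov and Zhang, 2005]{CZ}
Chernov, N. and Zhang, H.-K. (2005).
\newblock Billiards with polynomial mixing rates. {\em Nonlinearity}, 18:1527--1553.

\bibitem[Demers and Liverani, 2008]{DL}
Demers, M.~F. and Liverani, C. (2008).
\newblock Stability of statistical properties in two-dimensional piecewise hyperbolic maps. {\em Transactions of the American Mathematical Society}, 360:4777--4814.

\bibitem[Elgindi et~al., 2025]{ELM}
Elgindi, T.~M., Liss, K., and Mattingly, J.~C. (2025).
\newblock Optimal enhanced dissipation and mixing for a time-periodic, Lipschitz velocity field on $\mathbb{T}^2$. {\em Duke Mathematical Journal}, 174. arXiv:2304.05374.

\bibitem[Friedman and Ornstein, 1970]{FO}
Friedman, N.~A. and Ornstein, D.~S. (1970).
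\newblock On isomorphism of weak Bernoulli transformations. {\em Advances in Mathematics}, 5:365--394.

\bibitem[Hopf, 1939]{Hopf}
Hopf, E. (1939).
\newblock Statistik der geod\"atischen Linien in Mannigfaltigkeiten negativer Kr\"ummung. {\em Ber. Verh. S\"achs. Akad. Wiss. Leipzig}, 91:261--304.

\bibitem[Katok and Strelcyn, 1986]{KS}
Katok, A. and Strelcyn, J.-M. (1986).
\newblock {\em Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities}. Lecture Notes in Mathematics 1222. Springer.

\bibitem[Lewowicz, 1980]{Lew}
Lewowicz, J. (1980).
\newblock Lyapunov functions and topological stability. {\em Journal of Differential Equations}, 38:192--209.

\bibitem[Liss and Mattingly, 2026]{LM}
Liss, K.~L. and Mattingly, J.~C. (2026).
\newblock The Batchelor spectrum for a deterministically driven passive scalar. arXiv:2603.08904.

\bibitem[Liverani and Wojtkowski, 1995]{LW}
Liverani, C. and Wojtkowski, M.~P. (1995).
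\newblock Ergodicity in Hamiltonian systems. {\em Dynamics Reported}, 4:130--202.

\bibitem[Ma\~n\'e, 1977]{Mane}
Ma\~n\'e, R. (1977).
\newblock Quasi-Anosov diffeomorphisms and hyperbolic manifolds. {\em Transactions of the American Mathematical Society}, 229:351--370.

\bibitem[Myers~Hill et~al., 2022a]{MSWa}
Myers~Hill, J., Sturman, R., and Wilson, M. C.~T. (2022a).
\newblock Exponential mixing by orthogonal non-monotonic shears. {\em Physica D}, 434:133224. arXiv:2112.05463.

\bibitem[Myers~Hill et~al., 2022b]{MSWb}
Myers~Hill, J., Sturman, R., and Wilson, M. C.~T. (2022b).
\newblock A family of non-monotonic toral mixing maps. {\em Journal of Nonlinear Science}, 32:31. arXiv:2112.07346.

\bibitem[Myers~Hill et~al., 2023]{MSWc}
Myers~Hill, J., Sturman, R., and Wilson, M. C.~T. (2023).
\newblock Loss of exponential mixing in a non-monotonic toral map. arXiv:2303.08515.

\bibitem[Wojtkowski, 1985]{Woj}
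Wojtkowski, M. (1985).
\newblock Invariant families of cones and Lyapunov exponents. {\em Ergodic Theory and Dynamical Systems}, 5:145--161.

\bibitem[Young, 1998]{Young}
Young, L.-S. (1998).
\newblock Statistical properties of dynamical systems with some hyperbolicity. {\em Annals of Mathematics}, 147:585--650.

\end{thebibliography}

\end{document}
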